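\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\newcommand{\bC}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fD}{\mathfrak D}
\newcommand{\bn}{\mathbf n}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\U}{\mathrm U}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\ve}{\varepsilon}
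\newcommand{\vp}{\varphi}

\title[Pre-moduli spaces of Ricci solitons]{On pre-moduli spaces of Ricci solitons and the rigidity of symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We describe the pre-moduli space of a compact shrinking Ricci soliton as the critical set of an analytic function, and we determine it for every irreducible symmetric space of compact type: it is always a point. In particular all these spaces are rigid as Einstein manifolds, which settles the cases left open since the work of Koiso.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the local structure of the moduli space of shrinking Ricci solitons on a compact manifold $M$. These are the metrics $g$ with $\Ric+\nabla df=Eg$ for some function $f$ and some constant $E>0$. Podest\`a and Spiro \cite{PS} proved that the solitons near $g$ in a twisted slice form a real analytic set, the \emph{pre-moduli space}. It lies in a finite dimensional manifold tangent to the space $Z$ of essential infinitesimal solitonic deformations. When $Z\neq0$, their theorem does not say which analytic set occurs. In particular it does not decide whether $g$ is \emph{sol-rigid}, that is, isolated in the moduli space.

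\smallskip
The basic test case is that of the irreducible symmetric spaces of compact type. Koiso \cite{Ko1,Ko2} showed that those with infinitesimal Einstein deformations are
\begin{equation}\label{list}
\SU_r/\SO_r,\quad \SU_r,\quad \SU_{2r}/\Sp_r\quad(r\ge3),\qquad \mathrm E_6/\mathrm F_4,
\end{equation}
and the complex Grassmannians $\mathrm{Gr}_p(\bC^{p+q})$ with $p,q\geq2$. For solitons one has to add $\mathrm G_2$ and the remaining Hermitian symmetric spaces other than $S^2$.

Sol-rigidity of $\bC P^k$ was proved by Kr\"oncke \cite{Kr1} for even $k$ and by Li and Zhang \cite{LZ1} for odd $k$. Sun and Zhu \cite{SZ} treated $S^2\times S^2$. The second order obstruction to Einstein deformations is now known for all spaces in Koiso's list \cite{BHMW,NS,Ha,HSS1,HSS2}. It gives rigidity for $\SU_r$ and $\SU_r/\SO_r$ with $r$ odd, and Einstein rigidity for the Grassmannians with $p+q$ odd. On every other space of the list some deformations are integrable to second order. Their rigidity is raised as an open problem in the survey \cite{SS}, together with the solitonic question.

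\smallskip
Our aim is to settle both problems. We first write the pre-moduli space as the critical set of an analytic function $W=W(0)+W_3+W_4+\cdots$ on $Z$. This reduction is of a standard kind \cite{Si,SW,LZ2}. We use it to show that rigidity follows once the quartic term $W_4$ has no zeros on the critical cone of $W_3$. The work then consists in computing or estimating $W_4$. It leads to our main result, Theorem \ref{main}: \emph{the pre-moduli space of every irreducible symmetric space of compact type is a point. Hence every Ricci soliton, and in particular every Einstein metric, close to the symmetric metric is homothetic to it.}

\smallskip
The result is quantitative: the cube of the distance from $g$ is bounded by the error in the soliton equation. By a theorem of Li and Zhang, this gives new rigid non-compact shrinkers. We also find that \emph{every irreducible Hermitian symmetric space of compact type, except $S^2$, is dynamically unstable for the Ricci flow}. Reducible symmetric spaces are not treated here.

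\smallskip
In \S2 we introduce $W$ and prove the rigidity criterion. In \S3 we compute $W_4$ on the conformal deformations of an arbitrary Einstein metric. The spaces \eqref{list} are studied in \S4 and the Grassmannians in \S5. In \S6 we prove the main result and its consequences.

\smallskip
\noindent\emph{Notation.} We write $n=\dim M$. The Laplacian $\Delta$ is non-negative, and $\Delta_L$ is the Lichnerowicz Laplacian. On symmetric $2$-tensors of an Einstein manifold, $\Delta_L=\nabla^*\nabla+2E-2\mathring R$, where $\mathring Rg=\Ric$. An integral with no measure indicated is a mean value, and $(\cdot,\cdot)$, $\|\cdot\|$ are the corresponding $L^2$ product and norm. On an irreducible symmetric space with Cartan decomposition $\fg=\fk\oplus\fm$, the operator $\Delta_L$ is $2E$ times the Casimir operator of $\fg$, normalised to be $1$ on the adjoint module \cite{Ko1}.

\section{The pre-moduli spaces are critical sets}

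\subsection{The reduced functional}
Fix a soliton $(g,f_o)$ with constant $E$. To a metric $G$ and a function $f$ we associate the measure $m=V^{-1}e^{-f}\mu_G$, where $V$ is a constant, and the number
\[
\cF(G,f)=\int_M\big(\mathrm{scal}_G+|\nabla f|^2+E(2f+2-n)\big)\,dm .
\]
This is Perelman's entropy with a Lagrange multiplier. Its gradients in $G$ at fixed $m$, and in $f$ at fixed $G$, are the negatives of
\begin{equation}\label{EL}
\Ric_G+\nabla df-EG,\qquad \mathrm{scal}_G-2\Delta_Gf-|\nabla f|^2+E(2f-n).
\end{equation}
So its critical points are the solitons, with the additive constant in $f$ fixed. We normalise $f_o$ in this way and choose $V$ so that $m_o$ is a probability measure. For an Einstein metric, $f_o=0$.

We use the coordinates $(h,\psi)$ given by $G=g+h$ and $m=e^{-\psi}m_o$. Let $\cE$ be the $L^2(m_o)$-gradient of $\cF$, and let $\cS$ be the space of $C^{2,\alpha}$ pairs $(h,\psi)$ with $\Div(e^{-f_o}h)=0$. Every pair near $(g,f_o)$ can be moved into $\cS$ by a diffeomorphism (\cite[\S2]{PS}, \cite[\S2]{LZ2}). The pre-moduli space is the germ of $\cS\cap\cE^{-1}(0)$ at $0$.

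By \cite[Lemma 3.2]{PS}, the quadratic part of $\cF$ on $\cS$ is
\[
\cF_2(h,\psi)=\tfrac14(\mathcal Lh,h)+\|\nabla\psi\|^2-E\|\psi\|^2,\qquad \mathcal L=-\nabla^*\nabla-\nabla_{\nabla f_o}+2\mathring R .
\]
The operator $\mathcal L$ preserves the divergence condition, and the non-zero eigenvalues of the weighted Laplacian exceed $E$ \cite{CZ}. So the kernel of $\cF_2$ on $\cS$ is the space $Z$ of those $(h,0)\in\cS$ with $\mathcal Lh=0$.

\begin{theorem}\label{crit}
There are a real analytic function $W=W(0)+W_3+W_4+\cdots$ near $0\in Z$, with $W_k$ homogeneous of degree $k$, and an analytic embedding $v\mapsto P(v)=v+O(|v|^2)$ into $\cS$, such that the pre-moduli space is $P(\{\nabla W=0\})$. The function $W$ is invariant under the isometries of $g$.

Let $\cC=\{\nabla W_3=0\}$, and assume one of the following:
\begin{itemize}
\item[a)] $W_4$ has no zero on $\cC\setminus\{0\}$;
\item[b)] $W_3=0$, and $\nabla W_4$ has no zero on $Z\setminus\{0\}$.
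\end{itemize}
Then $g$ is sol-rigid, and for all small $(h,\psi)\in\cS$
\begin{equation}\label{cubic}
\|(h,\psi)\|^3_{C^{2,\alpha}}\le C\,\|\cE(h,\psi)\|_{C^{\alpha}} .
\end{equation}
\end{theorem}

\begin{proof}
By the analytic Implicit Function Theorem, for small $v\in Z$ there is a unique small $w(v)\in\cS\cap Z^\perp$ such that $\cE(v+w(v))$ is orthogonal to $\cS\cap Z^\perp$. Put $P(v)=v+w(v)$ and $W=\cF\circ P$. For small $v\in Z$ and $w\in\cS\cap Z^\perp$ the same theorem gives
\begin{equation}\label{LS}
\|w-w(v)\|_{C^{2,\alpha}}+|\nabla W(v)|\le C\|\cE(v+w)\|_{C^\alpha}.
\end{equation}
So every soliton in $\cS$ near $0$ comes from a critical point of $W$.

Conversely, if $\nabla W(v)=0$, then $\cE(P(v))=(L_Xg,0)$ for some $X$ orthogonal to the Killing fields. Diffeomorphism invariance gives $(L_Xg,L_XG)=0$. By Korn's inequality $\|L_X(G-g)\|\le\frac12\|L_Xg\|$ when $v$ is small. Hence $L_Xg=0$.

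By \eqref{LS}, it remains to prove $|\nabla W(v)|\geq c|v|^3$. This is clear under (b). Assume (a), and suppose that $\nabla W(t_iu_i)=o(t_i^3)$ with $t_i\to0$, $|u_i|=1$ and $u_i\to u$. Then
\[
\nabla W_3(u_i)+t_i\nabla W_4(u_i)=o(t_i).
\]
So $u\in\cC$ and $\nabla W_3(u_i)=O(t_i)$. The \L ojasiewicz inequality for $W_3$ at $u$ gives $W_3(u_i)=o(t_i)$. Pairing the last display with $u_i$, we get $3W_3(u_i)+4t_iW_4(u_i)=o(t_i)$. Hence $W_4(u)=0$, a contradiction.
\end{proof}

\subsection{Two tools}
The first lemma allows us to compute $W_4$ along any convenient curve, in any gauge.

\begin{lemma}\label{stat}
Let $\gamma(t)$ be a smooth curve of smooth pairs through $(g,f_o)$, whose velocity is $v\in Z$ modulo Lie derivatives. Write $\cE(\gamma(t))=t^2\cE_2+O(t^3)$, and let
\[
Q(\xi)=\cF_4+(\cE_2,\xi)+\cF_2(\xi)
\]
be the coefficient of $t^4$ in $\cF(\gamma(t)+t^2\xi)$. Then $v\in\cC$ if and only if $\cE_2\perp Z$, if and only if $Q$ has a stationary point. In this case $W_4(v)$ is the stationary value.
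\end{lemma}

\begin{proof}
By invariance, $\cE_2$ is orthogonal to the Lie derivatives. Together with $Z$, these span the kernel of the full Hessian. This proves the second equivalence.

The $Z$-component of $\cE_2$ is unchanged if we add $t^2\xi$ to the curve or pull it back by diffeomorphisms. So it may be computed on $P(tv)$, where it equals $\nabla W_3(v)$.

If $\xi$ is stationary, then $\cE=O(t^3)$ along $\gamma(t)+t^2\xi$. Move this curve into $\cS$, up to order $t^5$. By \eqref{LS} it becomes $P(v(t))+O(t^3)$, with $v(t)=tv+O(t^2)$. Since $\nabla W_3(v)=0$, the value of $\cF$ along it is $W(0)+t^4W_4(v)+O(t^5)$.
\end{proof}

Next, let $g_1$ be a metric whose volume form is a constant multiple of $m$. Let $\nabla$ be its connection and put $C=\nabla^G-\nabla$. Then $C^k_{kj}=\partial_jf$, so that
\begin{equation}\label{ric}
(\Ric_G+\nabla^Gdf)_{ij}=(\Ric_{g_1})_{ij}+\nabla_kC^k_{ij}-C^k_{il}C^l_{jk}.
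\end{equation}
Taking the trace and integrating by parts, we obtain
\begin{multline}\label{lag}
\int_M(\mathrm{scal}_G+|\nabla f|^2)\,dm\\
=\int_M\Big(\tr_G\Ric_{g_1}-\tfrac14|\nabla G|_G^2+\tfrac12\langle\nabla G,\nabla G^{\,t}\rangle_G\Big)dm,
\end{multline}
where $(\nabla G^{\,t})_{ijk}=\nabla_jG_{ik}$.

\section{Conformal deformations}

\subsection{The quartic term}
Let $g$ be Einstein, with $E=1$ and $n'=n-2>0$. Let $\Delta\vp=2\vp$ and $\|\vp\|=1$. Then $v=2(\vp g+\nabla d\vp)$ belongs to $Z$. Put
\[
T=d\vp\otimes d\vp,\qquad \kappa=\int\vp^4-3,\qquad y_\lambda=\|(\vp^2)_\lambda\|^2,\qquad t_\lambda=\|T_\lambda\|^2,
\]
where the subscript denotes the component in the $\lambda$-eigenspace of $\Delta_L$.

\begin{proposition}\label{conf}
We have $v\in\cC$ if and only if $T_2=0$, and then
\begin{equation}\label{W4conf}
\frac{W_4(v)}{n'}=\sum_{\lambda\ne2}\Big[\Big(2+\frac{12}{\lambda-2}\Big)y_\lambda+n'\,\frac{t_\lambda-\lambda^2y_\lambda/8}{\lambda-2}\Big].
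\end{equation}
\end{proposition}

\begin{proof}
The conformal change of the scalar curvature and an integration by parts give
\begin{multline*}
\cF(e^{2u}g_1,f_1+n'u)=\cF(g_1,f_1)\\
+\int_M\big[(e^{2u}-1)(2f_1-n')+2n'ue^{2u}-2\langle\nabla u,\nabla f_1\rangle-n'|\nabla u|^2\big]dm_1 .
\end{multline*}
Take $u=t\vp+t^2u_2$, $f_1=t^2w$ and $g_1=g+t^2k$, with $k$ transverse and traceless. Modulo Lie derivatives, this is the general second order correction. The coefficient of $t^4$ is the mean value of
\begin{align*}
&2n'\vp^4+8n'\vp^2u_2+(4\vp^2-\tfrac{n'}2\Delta\vp^2)w+n'\langle T,k\rangle\\
&\quad-n'u_2(\Delta-2)u_2-2w(\Delta-2)u_2+w(\Delta-1)w-\tfrac14\langle(\Delta_L-2)k,k\rangle .
\end{align*}
Put $D=(n-1)\lambda-n$. It does not vanish on the spectrum of $\Delta$, by Obata's theorem, because $2$ is not an eigenvalue of the round sphere. With $z=4-n'\lambda/2$, the stationary value in $(u_2,w)$ on the $\lambda$-eigenspace is
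\[
\frac{64n'^2(\lambda-1)+16n'(\lambda-2)z-n'(\lambda-2)z^2}{4(\lambda-2)D}\,y_\lambda .
\]
We have $\tr T_\lambda=(2-\frac\lambda2)(\vp^2)_\lambda$ and $\Div T_\lambda=-\frac\lambda4d(\vp^2)_\lambda$. Projecting $T_\lambda$ onto $(\vp^2)_\lambda g$ and $\nabla d(\vp^2)_\lambda$, we find that its transverse traceless part has squared norm
\[
t_\lambda-\frac{4(4-\lambda)(5\lambda-4)+n\lambda^3}{16D}\,y_\lambda .
\]
The stationary value in $k$ is $n'^2/(\lambda-2)$ times this number. Adding $2n'y_\lambda$ to the two contributions gives \eqref{W4conf}. For $\lambda=2$ a stationary point exists exactly when $T_2=0$.
\end{proof}

From now on we assume $T_0=\frac2ng$, as is the case on an irreducible symmetric space. We write $\mu=\lambda-4$, and $\sum'$ for the sum over $\lambda\neq0$. We have
\begin{equation}\label{rules}
\begin{aligned}
\textstyle\sum' y_\lambda&=2+\kappa, &\textstyle\sum'\mu y_\lambda&=-\tfrac43\kappa,\\
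\textstyle\sum' t_\lambda&=4-\tfrac4n+\tfrac14\textstyle\sum'\mu^2y_\lambda,\quad&
\textstyle\sum'\mu t_\lambda&=\tfrac{16}n-\tfrac18\textstyle\sum'(4+\mu)\mu^2y_\lambda .
\end{aligned}
\end{equation}
The second identity is $3\int\vp^2|\nabla\vp|^2=2\int\vp^4$, and the third is $|T|=\tr T$. The fourth follows from
\[
(\Delta_LT,T)=\int2|\nabla\vp|^2|\nabla d\vp|^2+\tfrac12\big|\nabla|\nabla\vp|^2\big|^2+2|\nabla\vp|^4
\]
and from Bochner's formula $|\nabla d\vp|^2=(1-\frac12\Delta)|\nabla\vp|^2$.

\begin{proposition}\label{pos}
If $T-\frac2ng$ lies in the sum of the eigenspaces with $\lambda>2$, then
\begin{align}
\frac{W_4(v)}{n'}&\ge4+\frac{16}n+{\sum}'\mu\Big[\frac34(n-14)+\frac{n'\mu}4+\frac{3\mu}{2+\mu}\Big]y_\lambda\label{fine}\\
&>4-(n-14)\kappa .\label{coarse}
\end{align}
\end{proposition}

\begin{proof}
Insert $\frac1{2+\mu}=\frac12-\frac\mu4+\frac{\mu^2}{4(2+\mu)}$ in \eqref{W4conf} and use \eqref{rules}. This gives
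\begin{multline*}
\frac{W_4(v)}{n'}=4+\frac{16}n-(n-14)\kappa\\
+{\sum}'\mu^2\Big[\frac{3y_\lambda}{2+\mu}+n'\Big(\frac{8+\mu}{32}y_\lambda+\frac{2t_\lambda-y_\lambda}{8(2+\mu)}\Big)\Big].
\end{multline*}
Projection onto $\nabla d(\vp^2)_\lambda$ shows that $t_\lambda\ge\lambda^3y_\lambda/(16(\lambda-1))$. So the coefficient of $n'$ in the bracket is at least
\[
\frac{3\lambda^2+8\lambda-12}{64(\lambda-1)}\,y_\lambda\ \ge\ \frac14y_\lambda .
\]
Both inequalities follow, since $\kappa=-\frac34\sum'\mu y_\lambda$.
\end{proof}

\subsection{Symmetric spaces with only conformal deformations}
The eigenfunctions $\vp$ of an irreducible Hermitian symmetric space are the functions $\vp(\gamma K)=\langle\mathrm{Ad}_\gamma^{-1}v,\zeta\rangle$. Here $v\in\fg$, and $\zeta$ spans the centre of $\fk$. So $\vp^2$ and $T$ are equivariant linear functions of $v\otimes v$. The non-zero values of $\lambda$ on $S^2\fg$ are as follows.
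\[
\begin{array}{l|l}
\mathfrak{su}_N&2,\quad 4+\frac4N,\quad 4-\frac4N\\[2pt]
\mathfrak{so}_{k+2}&4+\frac4k,\quad 2+\frac4k,\quad 4-\frac8k\\[2pt]
\mathfrak{sp}_r&4+\frac4{r+1},\quad 4-\frac2{r+1},\quad 2-\frac2{r+1}\\[2pt]
\mathfrak e_6&\frac{13}3,\quad 3\\[2pt]
\mathfrak e_7&\frac{38}9,\quad\frac{28}9
\end{array}
\]

\begin{proposition}\label{herm}
Let $M$ be $\mathrm G_2$, or an irreducible Hermitian symmetric space of compact type other than $S^2$ and $\mathrm{Gr}_p(\bC^{p+q})$, $p,q\geq2$. If $M\neq\Sp_r/\U_r$, then $W_4>0$ on the non-zero conformal deformations in $\cC$. If $M=\Sp_r/\U_r$, then on the conformal deformations $W_3=0$ and $\nabla W_4$ vanishes only at $0$.
\end{proposition}

\begin{proof}
\emph{The group $\mathrm G_2$.} Here $\vp$ is a matrix coefficient of the module $\mathbf 7$. The summands of $S^2(\mathbf7\otimes\mathbf7)$ are the $V\otimes V'$ with $V,V'\in\{\mathbf1,\mathbf{27}\}$ or $V,V'\in\{\mathbf7,\mathbf{14}\}$. The Casimir constants of $\mathbf7,\mathbf{14},\mathbf{27}$ are $\frac12,1,\frac76$. So $\lambda>2$, except on the trivial summand and on $\mathbf7\otimes\mathbf7$, and the latter does not occur in $T$ when $v\in\cC$. Since $n=14$, \eqref{coarse} gives $W_4>0$.

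\smallskip
\emph{The exceptional Hermitian spaces.} The only quartic invariant of $\fg$ is $|v|^4$. Averaging over the unit sphere of $\fg$ therefore gives
\begin{equation}\label{avg}
\kappa=-6/(\dim\fg+2).
\end{equation}
As $n>14$, \eqref{coarse} applies.

\smallskip
\emph{The quadrics $Q_k$, $k\ge5$.} Here $n=2k$. Since $\zeta\wedge\zeta=0$, only $\mu=\frac4k$ and $\mu=-2+\frac4k$ occur in $\vp^2$. For the second value the bracket in \eqref{fine} is $-\frac{15}2-\frac{(k-1)(k-2)}k$, so the summand is non-negative. For the first value the bracket is positive if $k\geq6$. If $k=5$ it equals $-\frac{19}{35}$, while \eqref{rules} gives $y_\lambda\le\frac54$. Thus $W_4>0$.

\smallskip
\emph{The spaces $\bC P^{N-1}$, $N\geq3$} (known from \cite{Kr1,LZ1}). The integral $\int\vp^3$ is a non-zero multiple of $i\tr v^3$. So $v\in\cC$ forces $v^2$ to be scalar and $N$ to be even. Only $\mu=\frac4N$ occurs in $\vp^2$, with $y_\lambda=\frac{2N}{N+3}$ by \eqref{rules}. The sum in \eqref{fine} is $-\frac{32}7$ for $N=4$, it is $-\frac{22}{27}$ for $N=6$, and it is positive for $N\geq8$. Again $W_4>0$.

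\smallskip
\emph{The spaces $\SO_{2r}/\U_r$, $r\geq5$.} Let $\pm iv_j$ be the eigenvalues of $v$, and put $x=\sum v_j^4/(\sum v_j^2)^2\in[\frac1r,1]$. Then $\kappa$ is an affine function of $x$, which we determine from two values. For $x=1$, the function $\vp$ is distributed like a coordinate on $S^{2r-2}$, so $\kappa=-6/(2r+1)$. On the unit sphere of $\fg$, the mean of $x$ is $(4r-1)/(\dim\fg+2)$ and the mean of $\kappa$ is \eqref{avg}. It follows that $\kappa$ is largest at $x=\frac1r$, where it equals $6/(r(2r-3)(2r+1))$. As $n=r(r-1)$, \eqref{coarse} gives $W_4>0$.

\smallskip
\emph{The spaces $\Sp_r/\U_r$, $r\geq2$.} There is no cubic invariant, so $W_3=0$. Define $x$ as before and put $\xi=rx-1$. For $x=1$, the function $\vp$ is distributed like a coordinate on $S^{2r}$, and the mean of $x$ is $(4r+1)/(\dim\fg+2)$. Hence
\[
\kappa=-\frac{6\,(1+(2r+1)\xi)}{r(2r+3)(2r-1)} .
\]

The value $\lambda_*=2-\frac2{r+1}$ belongs to the module $\Lambda^2_0\bC^{2r}$, of dimension $(2r+1)(r-1)$. This is the image of the map $\pi:S^2\fg\to\Lambda^2_0\bC^{2r}$ which sends $v\otimes v$ to the traceless part of $v^2$. Since $\zeta^2$ is scalar, $y_{\lambda_*}=0$. Use the trace form, take $|v|=1$, and let $e_i$ be an orthonormal basis of $\fm$. Then
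\[
\pi\pi^*=\frac{r+1}2,\qquad\sum_{i,j}\Big|\pi\Big(\frac{e_i\otimes e_j+e_j\otimes e_i}2\Big)\Big|^2=\frac{(r^2-1)(r+2)}4,
\]
and $|\pi(v\otimes v)|^2=\xi/(2r)$. Up to the complex structure, $\nabla\vp$ is a multiple of the $\fm$-component of $\mathrm{Ad}^{-1}_\gamma v$, whose mean square is $(r+1)/(2r+1)$. Since $\int|\nabla\vp|^2=2$, Schur orthogonality gives
\[
t_{\lambda_*}=\frac{2(r+2)(2r+1)\,\xi}{r(r+1)^3}.
\]
The four identities \eqref{rules} now determine $y_\lambda$ and $t_\lambda$ for the other two eigenvalues. Substituting in \eqref{W4conf}, we obtain
\begin{equation}\label{sp}
\frac{W_4(v)}{n'}=\frac{2(r+2)(2r+1)\,(P_r-\xi Q_r)}{r^2(r+1)(r+3)(2r+3)(2r-1)},
\end{equation}
where
\begin{align*}
P_r&=(r-1)(11r^3+33r^2+48r+32),\\
Q_r&=2r^5+9r^4+2r^3+19r^2+56r+32 .
\end{align*}

Suppose that $\nabla W_4(v)=0$ with $v\neq0$. Then $P_r=\xi Q_r$, and $v$ is a critical point of $x$. So the non-zero $|v_j|$ are all equal. If $k$ of the $v_j$ vanish, then $\xi=k/(r-k)$, and the equation becomes
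\[
P_r-2k(r^4+10r^3+12r^2+17r+20)=0 .
\]
This forces $1\le k\le5$. For each such $k$, the coefficients of this polynomial in $r$ change sign once, so it has one positive root. For $k=1,\dots,5$ that root lies in $(2,3)$, $(4,5)$, $(9,10)$, $(20,21)$, $(79,80)$, respectively. It is never an integer, and we have a contradiction.

\smallskip
The list is complete, since $Q_3=\Sp_2/\U_2$, $Q_4=\mathrm{Gr}_2(\bC^4)$, $\SO_6/\U_3=\bC P^3$ and $\SO_8/\U_4=Q_6$.
\end{proof}

\section{The spaces associated with Jordan algebras}

Let $M$ be one of the spaces \eqref{list}. Its tangent space is the traceless part $J_0$ of the Jordan algebra of Hermitian $r\times r$ matrices over a division algebra of dimension $a=1,2,4,8$, respectively, with $r=3$ if $a=8$. The holonomy acts by automorphisms. So the Jordan product, projected to $J_0$, defines a parallel map $\sigma:TM\to S^2TM$, whose associated cubic form is symmetric. By a result of Gasqui and Goldschmidt, the infinitesimal Einstein deformations are the tensors $\sigma(X)$ with $X$ a Killing field. For these facts see \cite[\S3]{HSS2}.

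We scale $g$ so that $E=ar/4$, and identify $T_oM$ isometrically with $J_0$ and its trace form. Then $n=(r-1)(2E+1)$. Put
\[
b=1-\tfrac a2,\qquad c=E+b=\frac{En}{\dim\fk},\qquad c_2=c-\tfrac2r,\qquad c_3=\tfrac E2+b-\tfrac3r .
\]
If $x\in J_0$ has eigenvalues $x_j$, then multiplication by $x$ has the eigenvalues $x_j$, and $\frac12(x_j+x_k)$ with multiplicity $a$ \cite[Ch.~IV]{FK}. Compressing to $J_0$, we get
\begin{equation}\label{traces}
\begin{gathered}
\tr\sigma(x)^2=c_2|x|^2,\qquad \tr\sigma(x)^3=c_3\langle\sigma(x)x,x\rangle,\\
\tr\sigma(x)^4=(\tfrac E4+b-\tfrac4r)|\sigma(x)x|^2+\tfrac{c_2}r|x|^4 .
\end{gathered}
\end{equation}
By polarisation, $\sigma^*\sigma=c_2$ and $\sigma^*(\sigma(x)^2)=c_3\sigma(x)x$. Moreover $\mathring R\sigma=\frac E2\sigma$, because $\sigma$ commutes with $\Delta_L$.

\begin{proposition}\label{jordan}
If $0\neq\sigma(X)\in\cC$, then $W_4(\sigma(X))>0$.
\end{proposition}

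\begin{proof}
Put $k=\sigma(X)$, $A=\nabla X$ and $Y=kX$, and let $v\in\fg$ generate $X$.

\smallskip
\emph{Step 1: a formula for $W_4$.} Since $A$ annihilates $\sigma$, the cyclic sum of $\nabla k$ vanishes. Consider the curve $G=g+tk$, $m=m_o$, and put $H=G^{-1}$. Then $C^l_{ij}=-tH^{lp}\nabla_pk_{ij}$, and by \eqref{lag}
\[
\cF=\mathrm{const}+\int E(\tr H+\log\det G)-\tfrac{t^2}2|\nabla k|^2_G .
\]
The Killing equation gives $\nabla^*\nabla k=Ek$ and $k^{ij}\nabla_i\nabla_jk=-\frac E2\sigma(Y)$. Also $\tr(\nabla_ik\nabla_jk)=-c_2(A^2)_{ij}$. The coefficient of $t^4$ is
\begin{multline*}
\int\tfrac{3E}4\tr k^4+\tfrac{c_2}2\langle k^2,A^2\rangle\\
-\tfrac12\big[2\tr(k^2\nabla_lk\nabla_lk)+\tr(k\nabla_lk\,k\nabla_lk)\big]-k^{ij}\tr(k\nabla_ik\nabla_jk).
\end{multline*}
The bracket integrates to $(\nabla k^3,\nabla k)=E\int\tr k^4$. The last term integrates to $-\frac E4(k^2,\sigma(Y))$. Since $\nabla Y=2kA$, \eqref{traces} gives
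\begin{equation}\label{F4}
\cF_4=\frac{Ec_2}{4r}\int|X|^4-\frac E{16}\Big(E+\frac4r\Big)\|Y\|^2-\frac{c_2}8\|\nabla Y\|^2 .
\end{equation}

By \eqref{ric} and the cyclic identity, the $t^2$ term of the first expression in \eqref{EL} is
\[
S=-\tfrac E2\sigma(Y)+\tfrac{c_2}2A^2+\sum_i\sigma(Ae_i)^2,\qquad \tr S=\tfrac12|\nabla k|^2 .
\]
As $f=-\frac{t^2}4|k|^2+O(t^3)$, the $t^2$ term of the second expression is $\tr S+\frac14(\Delta-2E)|k|^2=0$. By invariance, $\Div S=0$. Lemma \ref{stat} shows that $S$ has no component with $\Delta_L=2E$, and that
\begin{equation}\label{WJ}
W_4=\cF_4+\big(S,(\Delta_L-2E)^{-1}S\big).
\end{equation}

\smallskip
\emph{Step 2: the field $Y$.} Write $|X|^2=\rho+y$, with $\rho$ constant and $\int y=0$. The norm of $v$ is a combination of $|X|^2$ and $|A|^2$. Comparing mean values, we see that $|A|^2+c|X|^2$ is constant. Hence $\Delta y=2(E+c)y$. Moreover
\[
\nabla dy=-2A^2-2\mathring R(X\otimes X),\qquad 2\sigma^*(A^2)=(\Delta_L-3E)Y .
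\]
Therefore $(\Delta_L-2E)Y=-\sigma^*\nabla dy$. So $Y=Y_0+Y_1$, where $Y_0$ and $Y_1$ have eigenvalues $2E$ and $2(E+c)$. Now
\[
\sigma^*S=-\tfrac E2c_2Y+\tfrac12(\tfrac{c_2}2-c_3)(\Delta_L-3E)Y .
\]
Its $2E$-component is $-\frac E2(E+\frac b2)Y_0$, so $Y_0=0$. Thus
\[
\sigma^*S=\beta Y,\qquad\beta=-\tfrac E2c_2+(\tfrac2r-\tfrac b2)(b+\tfrac E2).
\]

For any vector $z$, using $[A,k]=\sigma(AX)$,
\[
\langle\Div\sigma(Y),z\rangle=2\tr(\sigma(z)kA)=-c_2\langle AX,z\rangle=\tfrac{c_2}2dy(z).
\]
Pairing $2cY=-\sigma^*\nabla dy$ with $Y$, we conclude that
\[
\|Y\|^2=\frac{c_2(E+c)}{2c}\|y\|^2,\qquad\|\nabla Y\|^2=(E+2c)\|Y\|^2 .
\]

\smallskip
\emph{Step 3: a lower bound.} All Casimir constants on $S^2\fg$ are $0$ or at least $1$. So the only negative term in the second summand of \eqref{WJ} comes from the invariant part $\frac{Ec_2\rho}{2n}g$ of $S$. It equals $-Ec_2^2\rho^2/(8n)$. Of the positive terms we keep only the one in the image of $\sigma$, namely
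\[
\frac{\beta^2}{2cc_2}\|Y\|^2\ge-\Big(\frac\beta2+\frac{cc_2}8\Big)\|Y\|^2 .
\]
Together with \eqref{F4}, this gives
\begin{multline}\label{JB}
\frac{32}{c_2}W_4\ge2a(\rho^2+\|y\|^2)-\frac{4Ec_2}n\rho^2\\
-(E+c)\Big(\frac{5E^2+8Eb+2b^2}c+\frac4r\Big)\|y\|^2 .
\end{multline}

\smallskip
\emph{Step 4: the ratio $\rho^2/\|y\|^2$.} If $a=2$, then $X=v_1+\mathrm{Ad}\,v_2$ in a left trivialisation. So $\rho=|v_1|^2+|v_2|^2$ and $\|y\|^2=4|v_1|^2|v_2|^2/n\leq\rho^2/n$, with $n=r^2-1$. The right side of \eqref{JB} exceeds $3\rho^2-\frac52r^2\|y\|^2$, which is positive for $r\geq3$.

In the other cases $\fg$ is simple. Let $d=\dim\fg$ and $|v|=1$. If $\fg=\mathfrak{su}_N$, the cubic form of $\sigma$ is the restriction of the cubic invariant to $\fm$. So $Y_0=0$ means that $v\otimes v$ has no adjoint component. The same holds trivially for $\mathfrak e_6$.

Thus $v\otimes v$ has a trivial component, of squared norm $1/d$, and two others. The Casimir operator has expectation $2$ in $v\otimes v$, and this determines their norms. Let $V$ be the summand with Casimir constant $1+c/E$, and let $w$ be the squared norm of the component in $V$. The orthogonal projection onto $\fm$ has only a trivial component and a component in $V$. So Schur orthogonality gives
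\[
\frac{\|y\|^2}{\rho^2}=\frac{w\,d\,(d-n)}{n\dim V}.
\]
The values are as follows.
\[
\begin{array}{c|c|c|c}
&w&\dim V&\rho^2/\|y\|^2\\\hline
a=1,\ N=r&\frac{N+2}{2(N+1)}&\frac14N^2(N-1)(N+3)&\frac12r(r+3)\\[2pt]
a=4,\ N=2r&\frac{N-2}{2(N-1)}&\frac14N^2(N+1)(N-3)&r(2r-3)\\[2pt]
a=8&\frac5{24}&650&20
\end{array}
\]
Estimating term by term, the right side of \eqref{JB} divided by $\|y\|^2$ is greater than
\begin{align*}
&(r+1)(r+2)-\tfrac{r(r+4)}4-\tfrac{(r+1)(5r+6)}8-\tfrac83=\tfrac{r^2+5r}8-\tfrac{17}{12}&&(a=1),\\
&8(2r^2-3r+1)-4r(r-2)-(2r-1)(5r-3)-8=(2r+1)(r-3)&&(a=4),\\
&336-44-174&&(a=8).
\end{align*}
All three numbers are non-negative for $r\geq3$.
\end{proof}

\section{The complex Grassmannians}

Let $M=\mathrm{Gr}_p(\bC^N)$, with $N=p+q$ and $2\le p\le q$. We put
\begin{gather*}
d=pq,\quad\delta=d-1,\quad\ve=q-p,\quad\tau=N^2-4,\quad\Pi=\delta^2-\ve^2>0,\\
\theta_1=\frac qN,\quad\theta_2=\frac pN,\quad j_1=\frac d{N^2-1},\quad j_2=\frac{d-1}{N^2-4},\quad j_3=\frac{d-2}{N^2-9}.
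\end{gather*}
Here $\dim Z=2(N^2-1)$, see \S6. The holomorphic tangent bundle is $\mathrm{Hom}(\mathsf S,\mathsf Q)$, where $\mathsf S$ is the tautological bundle and $\mathsf Q=\mathsf S^\perp$. We use the trace form as metric, so that $E=N$, and put $\square=\frac12\Delta_L$. Left and right multiplications are denoted by $L$ and $R$, and $b\otimes b^*$ is the map $Y\mapsto b\tr(b^*Y)$.

A traceless Hermitian matrix $v$ has blocks $\left(\begin{smallmatrix}a&b^*\\b&c\end{smallmatrix}\right)$ with respect to $\mathsf S\oplus\mathsf Q$. We put $\vp=\tr a=-\tr c$. For $X$ of type $(1,0)$,
\[
\nabla_Xa=b^*X,\quad\nabla_Xc=-Xb^*,\quad\nabla_Xb=cX-Xa,\quad\nabla_Xb^*=0 ,
\]
and $\ddb\vp=L_c-R_a$.

\subsection{Hermitian metrics}
Let $G$ be Hermitian, viewed as an endomorphism of $T^{1,0}M$, and let $m=e^{-\psi}m_o$. Apply \eqref{lag} with $g_1$ a K\"ahler metric whose volume form is proportional to $m$ \cite{Ya}. We get
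\begin{equation}\label{Phi}
\tfrac12\cF=\int_M\Big[\tr\big(G^{-1}(N+\ddb\psi)\big)+N(\log\det G+\psi-\delta)-\tfrac14|\Theta|_G^2\Big]dm ,
\end{equation}
where $\Theta$ is the torsion of the Chern connection. The quadratic part of \eqref{Phi} is
\begin{equation}\label{hess}
\tfrac N2\|k\|^2-\tfrac14\|\partial k\|^2-\tfrac1{2N}\|(\square-N)\psi\|^2,\qquad k=G-1-\tfrac1N\ddb\psi .
\end{equation}
Here $\partial k=0$ for closed $k$, and $\|\partial k\|^2=2(\square k,k)$ for coclosed $k$.

Take two traceless Hermitian matrices $w$ and $x$, with blocks $a,b,c$ and $a',b',c'$. Consider the curve
\[
G=e^{t\vp'}H^{-1},\qquad\psi=-t\vp',\qquad H(Y)=(1-t\theta_2c)\,Y\,(1-t\theta_1a).
\]
Its torsion is
\[
\Theta(X,Y)=Y\vartheta_1X-X\vartheta_1Y+\tr(\vartheta_0X)Y-\tr(\vartheta_0Y)X,
\]
where $\vartheta_0=tb'^*$ and $\vartheta_1=t\theta_1(1-t\theta_1a)^{-1}b^*+t\theta_2b^*(1-t\theta_2c)^{-1}$. One has
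\begin{equation}\label{norm}
|\Theta|^2=2\delta(|\vartheta_0|^2+|\vartheta_1|^2)+4\ve\operatorname{Re}\langle\vartheta_0,\vartheta_1\rangle .
\end{equation}
The form $K(w)=\theta_1R_a+\theta_2L_c$ is coclosed, and the velocity of the curve lies in the kernel of \eqref{hess}. The anti-Hermitian part of the linearised equation vanishes too, because $\fg$ has no weight $2$ for the centre of $\fk$. A Lie derivative of adjoint type has no torsion, while \eqref{norm} is definite since $\Pi>0$. Hence $(x,w)$ parametrises $Z$, modulo Lie derivatives.

By \eqref{Phi} and \eqref{norm}, the coefficient of $t^4$ in $\frac12\cF$ is
\begin{equation}\label{Phi4}
\begin{aligned}
\Phi_4=\int\Big\{&\tfrac{N\delta}8\vp'^4+\tfrac{N\ve}6\vp'^3\vp+\tfrac N4\vp'^2(q\theta_1^2\tr a^2+p\theta_2^2\tr c^2)\\
&+\tfrac N3\vp'(q\theta_1^3\tr a^3+p\theta_2^3\tr c^3)+\tfrac N4(q\theta_1^4\tr a^4+p\theta_2^4\tr c^4)\\
&-\tfrac\delta2\big[\theta_1\theta_2\tr ab'^*cb'+\theta_1^4\tr a^2b^*b+\theta_2^4\tr c^2bb^*\\
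&\qquad\quad-\theta_1\theta_2(\theta_1^2+\theta_2^2)\tr ab^*cb\big]\Big\}.
\end{aligned}
\end{equation}

Let $(S,\varpi)$ be the $t^2$ term of the gradient of \eqref{Phi} in $(G,\psi)$, and let a subscript $[k]$ denote the coefficient of $t^k$. Varying $G$ and integrating by parts, we see that $S$ is the Hermitian part of
\begin{multline*}
\big(Ne^{t\vp'}-(N-t\,\ddb\vp')H\big)_{[2]}-\Theta_{[1]}(b',\cdot)+\tfrac12U_1+\tfrac14U_2\\
+\sum_X\Big(\nabla_{\bar X}\tilde\Theta_{[2]}(X,\cdot)-(\nabla_{\bar X}K)\Theta_{[1]}(X,\cdot)\Big).
\end{multline*}
Here $\tilde\Theta$ is $\Theta$ with $\vartheta_i$ replaced by $(1-t\theta_1a)\vartheta_i(1-t\theta_2c)$, the sums run over unitary bases, and
\[
\langle U_1X,X\rangle=\sum_Y|\Theta_{[1]}(X,Y)|^2,\qquad\langle U_2X,X\rangle=\sum_{Y,Y'}|\langle\Theta_{[1]}(Y,Y'),X\rangle|^2 .
\]
The sums are evaluated by $\sum XPX^*=\tr P$, $\sum X^*PX=\tr P$ and $\sum X\tr(X^*P)=P$. With $(w^2)^\circ$ the traceless part of $w^2$, the result is
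\begin{equation}\label{S}
\begin{aligned}
S={}&\tfrac N2\vp'^2+\tfrac\delta2b'\otimes b'^*+\tfrac\ve2(b\otimes b'^*+b'\otimes b^*)\\
&+\tfrac1N(\ve\vp\vp'+q^2\tr aa'-p^2\tr cc')+\tfrac12(|b|^2-b\otimes b^*)\\
&+\tfrac\ve{2N}(qL_{bb^*}-pR_{b^*b})+\tfrac dN\big(K((w^2)^\circ)-L_cR_a\big).
\end{aligned}
\end{equation}
Let $\fD$ be the adjoint of $\ddb$. Varying $\psi$, we find
\begin{equation}\label{varpi}
\begin{aligned}
\varpi={}&\tfrac N2(1-\delta)\vp'^2-N\ve\vp\vp'+\tfrac dN\vp^2-\tfrac N2(q\theta_1^2\tr a^2+p\theta_2^2\tr c^2)\\
&-\langle K,\ddb\vp'\rangle+\tfrac\delta2(|b|^2+|b'|^2)+\ve\operatorname{Re}\langle b,b'\rangle+\theta_1\theta_2\,\fD(L_cR_a).
\end{aligned}
\end{equation}

\subsection{Decomposition of quadratic expressions}
For $s=\pm1$ put
\[
\nu=N+s,\qquad\ell=N+2s,\qquad\varrho=\frac{N(N+3s)}{(p+s)(q+s)} .
\]
Let $\Sigma^s$ be the symmetric or exterior square of $\bC^N$. Let $V_s\subset\mathrm{End}\,\Sigma^s$ consist of the elements with zero partial trace. It is irreducible, of dimension $\frac14N^2(N-s)(N+3s)$, and $\square=2\nu$ on it.

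For $\Xi\in V_s$, read the block of $\Xi$ on $\mathsf S\otimes\mathsf Q$ as an endomorphism $2\Psi(\Xi)$ of $\mathrm{Hom}(\mathsf S,\mathsf Q)$. Define
\[
A(\Xi)=-\tr_{\mathsf Q}\Psi,\qquad C(\Xi)=-\tr_{\mathsf S}\Psi,\qquad y(\Xi)=-\tr\Psi .
\]
Let $v^2=\alpha+\bn$, with $\alpha$ scalar and $\bn$ traceless. Then $v\otimes v$ acts on $\Sigma^s$ as $\Xi(v,v)+\frac s\ell(\bn\otimes1+1\otimes\bn)+\frac{s\alpha}\nu$, with $\Xi(v,v)\in V_s$. Taking blocks, we get
\begin{equation}\label{blocks}
\begin{aligned}
L_cR_a+s\,b\otimes b^*&=2\Psi+\tfrac s\ell(R_{a_\bn}+L_{c_\bn})+\tfrac{s\alpha}\nu,\\
\vp a+sa^2&=2A+\tfrac s\ell((p+2s)a_\bn+\vp_\bn)+\tfrac{s\alpha}\nu(p+s),\\
-\vp c+sc^2&=2C+\tfrac s\ell((q+2s)c_\bn-\vp_\bn)+\tfrac{s\alpha}\nu(q+s).
\end{aligned}
\end{equation}
Also $b^*b=\alpha+a_\bn-a^2$ and $bb^*=\alpha+c_\bn-c^2$. These identities and their polarisations split every term of \eqref{S} and \eqref{varpi} into trivial, adjoint and $V_\pm$ components. Differentiating their traces gives
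\[
\ddb y=2(s\Psi-R_A-L_C).
\]

The $V_s$-component of $P\in\mathrm{End}\,\Sigma^s$ has squared norm
\[
|P|^2-\tfrac4\ell|P_1|^2-\tfrac2{N\nu}|\tr P|^2,
\]
where $P_1$ is the traceless part of the partial trace. By Schur orthogonality, $\|\vp_\bn\|^2=\frac{j_1}N\tr\bn^2$ and
\begin{equation}\label{gram}
\begin{gathered}
\|y\|^2=\frac{2j_1}{N\ell\varrho}|\Xi|^2,\qquad\|\Psi\|^2=\tfrac\ell2(\nu-s\varrho)\|y\|^2,\\
\|A\|^2=\tfrac12((p+s)\varrho-\nu)\|y\|^2,\qquad\|C\|^2=\tfrac12((q+s)\varrho-\nu)\|y\|^2 .
\end{gathered}
\end{equation}
It follows that $\fD y=-2\nu y$, $\fD R_A=-(p+s)\nu y$, $\fD L_C=-(q+s)\nu y$ and $\fD\Psi=sN\nu y$.

\subsection{The quartic term}

\begin{lemma}\label{cone}
The pair $(x,w)$ lies in $\cC$ if and only if $(x+w)^2$ and $(x-w)^2$ are scalar. In this case $W_4$ is the stationary value of Lemma \ref{stat} among Hermitian corrections.
\end{lemma}

\begin{proof}
Let $\bn_1$ and $\bn_2$ be the traceless parts of $x^2+w^2$ and $\frac12(xw+wx)$. By \eqref{blocks}, the adjoint component of $S$ is, modulo closed forms,
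\[
\tfrac N\tau\big(\vp_{u}+R_{a_{u'}}+L_{c_{u'}}\big),\qquad u=\ve\bn_1+2\delta\bn_2,\quad u'=\tfrac\delta2\bn_1+\ve\bn_2 .
\]
It must be closed if $(x,w)\in\cC$. By \eqref{norm} and $\Pi\neq0$, it is closed exactly when $\bn_1=\bn_2=0$.

If it is closed, \eqref{hess} provides an equivariant Hermitian correction which removes $S$ and $\varpi$. The remaining $\cE_2$ is anti-Hermitian, equivariant, quadratic in $(x,w)$, and orthogonal to all Lie derivatives. Its $(2,0)$ part has weight $2$ for the centre of $\fk$, so it depends only on the off-diagonal blocks. Since $S^2T^{1,0}M$ has two irreducible summands, it is a combination of $(2,0)$-Hessians of functions $\vp_{v}\vp_{v'}$ and $\tr a_va_{v'}$, with $v,v'\in\{x,w\}$. So $\cE_2$ is the anti-Hermitian part of a Lie derivative of $g$. Hence $\cE_2=0$.
\end{proof}

For odd $N$ we get $\cC=\{0\}$. In general, on $\cC$ we can write
\[
x^2=\alpha+\bn,\qquad w^2=\beta-\bn,\qquad xw+wx=2\gamma,
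\]
with scalars $\alpha,\beta,\gamma$ and traceless $\bn$. Put $\varsigma=\alpha+\beta$, $D=\alpha\beta-\gamma^2$ and $\eta=\frac1N\tr\bn^2$. Since $|[x,w]|^2=4N(D-\eta)$, we have $0\le\eta\le D$.

\begin{lemma}\label{formula}
On $\cC$ we have $W_4=2Nj_1\mathcal W$, where
\begin{equation}\label{WG}
\begin{aligned}
(N^2-9)\mathcal W={}&\frac\Pi\tau\Big[\frac{11\delta}4(\varsigma^2+4\gamma^2)+\ve\varsigma\gamma\Big]
+\frac{(\delta-1)\ve^2}\tau\Big[\delta(\varsigma^2+4\gamma^2)+4\ve\varsigma\gamma\Big]\\
&-\Pi\Big[4\gamma^2+\frac{\beta^2}2+\rho_0(D-\eta)+\rho_1\eta\Big],
\end{aligned}
\end{equation}
and
\[
\rho_0=\frac32-\frac3{2N^2},\qquad\rho_1=3-(N^2-9)\Big(\frac9{8\tau}+\frac{2d+3}{2\tau^2}\Big).
\]
\end{lemma}

\begin{proof}
By \eqref{hess}, $\frac12W_4$ is $\Phi_4$ plus one stationary value for each component of $(S,\varpi)$.

\smallskip
\emph{The trivial component.} It is $S=\frac N{N^2-1}S_0$ and $\varpi=\frac12Nj_1\alpha$, where
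\[
S_0=\tfrac{2d-1}2\alpha+\ve\gamma+\big(\tfrac d{N^2}+\tfrac\delta2\big)\beta .
\]
It contributes $-\big(S_0^2-\frac d4\alpha^2\big)/(2(N^2-1))$ to $\mathcal W$.

\smallskip
\emph{The adjoint component.} For $S$ it is the closed form $-\frac{2\ve d}{N^2\tau}\ddb\vp_\bn$. The corresponding $\psi$-mode in \eqref{hess} is a Lie derivative and has no source. The contribution to $\mathcal W$ is $-2\ve^2d^2\eta/(N^4\tau^2)$.

\smallskip
\emph{The components in $V_s$.} Let $\Xi_1=\Xi(x,x)$, $\Xi_2=\Xi(x,w)$ and $\Xi_3=\Xi(w,w)$. Put
\begin{align*}
\Lambda&=\tfrac\delta2\Xi_1+\ve\Xi_2,&
\Lambda_0&=\tfrac N2\Xi_1+\tfrac{s\ve\nu}N\Xi_2-\tfrac s2\Xi_3,\\
\Lambda_1&=N\Lambda+s(\tfrac{N^2}2-d-sN)\Xi_3,&
\Lambda_2&=N\Xi_1+\tfrac{2s\ve\nu}N\Xi_2+\tfrac{s\nu(2d-sN)}N\Xi_3 .
\end{align*}
From \eqref{S}, \eqref{varpi} and \eqref{blocks}, the $V_s$-components satisfy
\begin{gather*}
S\equiv R_{A(\Lambda-\frac s2(p+s)\Xi_3)}+L_{C(\Lambda-\frac s2(q+s)\Xi_3)}+y(\Lambda_0)\quad\text{modulo closed forms},\\
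\fD S=\nu\,y(\Lambda_1-\Lambda_2),\qquad N\varpi+\fD S=-\tfrac\ell2y(\Lambda_2).
\end{gather*}
The coclosed part $S^{c}$ has squared norm $\|S\|^2-\|\fD S\|^2/(4\nu^2)$, and this may be computed on any representative modulo closed forms. By \eqref{hess}, the stationary value is
\[
\frac{\|S^c\|^2}{2\ell}-\frac{\|y(\Lambda_1-\Lambda_2)\|^2}{8N}+\frac{\|y(\Lambda_2)\|^2}{8N}=j_1\sum_{i\le j}f_{ij}\,g_{ij},
\]
where $j_1g_{ij}=(y(\Xi_i),y(\Xi_j))$. With $\pi=\delta(13-d)$, the relations \eqref{gram} give
\begin{align*}
f_{11}&=\tfrac{s\delta(\delta-6)}8+\tfrac{3N\delta}8+\tfrac\pi{8\ell}-\tfrac{s\delta^2\varrho}{16},\\
f_{12}&=\ve\big[s(\tfrac{3\delta}2-1)+\tfrac N2+\tfrac{7-3d}{2\ell}-\tfrac{s\delta\varrho}4\big],\\
f_{22}&=\ve^2\big[\tfrac{3s}2-\tfrac3{2\ell}+\tfrac\delta{2N^2}(N+\tfrac1\ell)-\tfrac{s\varrho}4\big],\\
f_{13}&=s\big[\delta(\tfrac d2-\tfrac{N^2}8-\tfrac74)+\tfrac{N^2-d}4\big]+\tfrac{\delta d}{4N}-\tfrac{N(3\delta+4)}8+\tfrac\pi{4\ell}+\tfrac{\delta\ell\varrho}8,\\
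f_{23}&=\ve\big[s(d-\tfrac{N^2}4-2-\tfrac d{2N^2})-\tfrac N4-\tfrac dN+\tfrac{7-3d}{2\ell}+\tfrac{\ell\varrho}4\big],\\
f_{33}&=\tfrac18\big[s(\tfrac{5N^2+15-9d}2-\tfrac{4d^2}{N^2})+N(\tfrac{5d}2+3)-\tfrac{5d^2+2d}N+\tfrac\pi\ell-\tfrac{s\ell^2\varrho}2\big].
\end{align*}
On $\cC$ we have $\tr x^2w^2=N(\alpha\beta-\eta)$ and $\tr xwxw=N(2\gamma^2-\alpha\beta+\eta)$. With $w_0=N/(\nu\varrho)$ and $w_1=sN/(\ell^2\varrho)$, this gives
\begin{gather*}
g_{11}=\alpha^2w_0+\eta w_1,\quad g_{33}=\beta^2w_0+\eta w_1,\quad g_{12}=\alpha\gamma w_0,\quad g_{23}=\beta\gamma w_0,\\
g_{13}=(\gamma^2-\tfrac{sD}N)w_0+\tfrac{N+4s}N\eta w_1,\qquad g_{22}=(\gamma^2+\tfrac{\nu D}{2N})w_0-\tfrac\ell N\eta w_1 .
\end{gather*}

\smallskip
\emph{The term $\Phi_4$.} Each integral in \eqref{Phi4} is an $L^2$ product of two quadratic expressions, so it is computed by \eqref{blocks} and \eqref{gram}. After division by $j_1$, the mean values are
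\begin{align*}
\vp'^4&:\ 3j_3\alpha^2+6(j_2-j_3)\eta,\qquad\vp'^3\vp:\ 3j_3\alpha\gamma,\qquad\vp'\tr a^3:\ 3j_3\beta\gamma,\\
\vp'^2\tr a^2&:\ (p-Nj_3)\gamma^2+\tfrac1N\big[(p^2-3j_3)D+(8j_2-6j_3-\tfrac{4\ve p}\tau)\eta\big],\\
\tr ab'^*cb'&:\ -Nj_3\gamma^2-\tfrac1N\big[(d+3j_3)D-(d+1+4j_2-6j_3)\eta\big],\\
\tr ab^*cb&:\ -Nj_3\beta^2+N(2j_3-j_2)\eta,\\
\tr a^2b^*b&:\ Nj_3\beta^2+N\big(\tfrac{pN+d-3}\tau-2j_3\big)\eta,\\
\tr(a^4+a^2b^*b)&:\ \tfrac1q\big[(pN-1)\beta^2+\tfrac{p^2N^2+N^2+4-6pN}\tau\,\eta\big].
\end{align*}
The terms with $c$ in place of $a$ follow by exchanging $p$ and $q$, and changing the signs of $\ve$, $\vp$ and $\vp'$.

\smallskip
It remains to add $\Phi_4/(Nj_1)$, the first two contributions, and $\frac1N\sum_s\sum_{i\leq j}f_{ij}g_{ij}$. The sums over $s$ are done by partial fractions, using
\begin{align*}
\textstyle\sum w_0&=3j_3-j_1,&\textstyle\sum sw_0&=N(j_1-j_3),\\
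\textstyle\sum w_0/\ell&=N(j_1-2j_2+j_3),&\textstyle\sum sw_0/\ell&=4j_2-j_1-3j_3,\\
\textstyle\sum w_1&=\tfrac{2\delta(N^2+4)}{\tau^2}+\tfrac{4(d-2)}\tau-6j_3,&\textstyle\sum sw_1&=N\big(2j_3-\tfrac{8\delta}{\tau^2}-\tfrac{2(d-2)}\tau\big).
\end{align*}
Put
\[
u=\tfrac\delta4\big[(d-13)j_2-(d-16)j_3\big],\qquad \Pi'=\frac\Pi{N^2-9}.
\]
The coefficients in $\mathcal W$ are
\begin{align*}
\alpha^2&:\ u,\qquad\beta^2:\ u-\tfrac12\Pi',\qquad\gamma^2:\ 6u-4\Pi',\qquad D:\ 2u-\tfrac43\Pi'-\tfrac\Pi{6N^2},\\
\alpha\gamma,\ \beta\gamma&:\ \ve\big[(3d-7)j_2-(3d-8)j_3\big],\\
\eta&:\ -\tfrac53\Pi'+\Pi\big(\tfrac9{8\tau}+\tfrac1{6N^2}+\tfrac{2d+3}{2\tau^2}\big).
\end{align*}
Since $\tau=4\delta+\ve^2$, this is \eqref{WG}.
\end{proof}

\begin{remark}
Formally setting $p=1$ gives $\Pi=0$. Then \eqref{WG} depends only on $x+w$, as it must, because $x-w$ is a gauge direction on $\bC P^{N-1}$. For $N=4$ and $w=0$ its value agrees with that obtained from \eqref{W4conf}.
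\end{remark}

\begin{proposition}\label{grass}
For $\mathrm{Gr}_p(\bC^{p+q})$ with $p,q\geq2$, we have $W_4>0$ on $\cC\setminus\{0\}$.
\end{proposition}

\begin{proof}
We may assume that $N$ is even and $\varsigma=1$. We have $\rho_1=\frac{299}{144}$ for $N=4$, and $\rho_1\le3-\frac{243}{256}$ for $N\geq6$. So $\rho_0,\rho_1<\frac{25}{12}$, and the last bracket of \eqref{WG} is at most
\[
\tfrac{23}{12}\gamma^2+\tfrac{25}{12}\beta(1-\beta)+\tfrac12\beta^2\le\tfrac{23}{12}\gamma^2+\tfrac{625}{912}<\tfrac{23}{12}\gamma^2+\tfrac{11}{16}.
\]
Put $e=\ve/\delta$. The second bracket of \eqref{WG} equals $\Pi/\delta+\delta(2\gamma+e)^2$, and $\Pi\le\delta^2$. Hence
\[
\frac{\tau(N^2-9)}\Pi\mathcal W>\frac{10}3\delta\gamma^2+\ve\gamma+\ve^2\Big[\frac5{16}-\frac1\delta-\frac{23}{12}\gamma^2+\frac{\delta-1}\delta(2\gamma+e)^2\Big].
\]
This proves the claim if $\ve=0$.

Otherwise $\delta\geq7$. Since $(p-2)(q+2)\geq0$, we have $2\ve\le\delta-3$, and so $e^2\le\frac14-\frac1\delta$. Minimising in $\gamma$,
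\[
\tfrac{10}3\delta\gamma^2+\ve\gamma\ge-\tfrac{3\ve^2}{40\delta},\qquad-\tfrac{23}{12}\gamma^2+\tfrac67(2\gamma+e)^2\ge-\tfrac{11}{10}e^2 .
\]
The right side above is therefore at least $\ve^2\big(\frac5{16}-\frac{11}{40}+\frac1{40\delta}\big)>0$.
\end{proof}

\section{Solitonic rigidity of symmetric spaces}

\begin{theorem}\label{main}
Let $(M,g)$ be a compact manifold whose universal cover is an irreducible symmetric space of compact type. Then the solitonic pre-moduli space at $g$ is a point, and \eqref{cubic} holds. In particular, every Ricci soliton, and hence every Einstein metric, sufficiently $C^{2,\alpha}$-close to $g$ is homothetic to $g$.
\end{theorem}

\begin{proof}
Pairs in the slice lift to pairs in the slice of the universal cover. So we may assume that $M$ is simply connected.

For an Einstein metric, $Z$ is the direct sum of the infinitesimal Einstein deformations and of the tensors $E\vp g+\nabla d\vp$ with $\Delta\vp=2E\vp$ (\cite[\S4]{PS}, \cite{Kr1}). By \cite{Ko1}, the first summand is non-zero only for the spaces \eqref{list} and the Grassmannians of \S5, where it is isomorphic to $\fg$ (see also \cite[\S3]{HSS2}).

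For the second summand we use Freudenthal's formula (cf.\ \cite{Ko2,CH}). A non-trivial irreducible module of a compact simple Lie algebra with Casimir constant at most $1$ is adjoint or fundamental. Among these, only the adjoint module has constant $1$, and only the module $\mathbf7$ of $\mathrm G_2$ has constant $\frac12$. So $2E$ is an eigenvalue exactly when $M=\mathrm G_2$ or $\fk$ has a centre, that is, when $M$ is Hermitian. On $S^2$ the tensors $E\vp g+\nabla d\vp$ vanish.

Thus either $Z=0$, or $M$ and all of $Z$ are covered by one of Propositions \ref{herm}, \ref{jordan} and \ref{grass}. In each case (a) or (b) of Theorem \ref{crit} holds. Finally, the constant and the potential of a soliton close to $g$ are close to those of $g$, by the traced soliton equation. So after rescaling it defines a point of the pre-moduli space.
\end{proof}

Let $f_G$ be the minimiser of Perelman's entropy at the fixed scale, normalised so that the second expression in \eqref{EL} vanishes. Then \eqref{cubic} bounds $\|G-g\|^3_{C^{2,\alpha}}$, modulo diffeomorphisms, by $\|\Ric_G+\nabla df_G-EG\|_{C^\alpha}$. By \cite[\S2]{LZ2}, this means that $g$ has an obstruction of order $3$. Li and Zhang \cite[Theorem 1.2]{LZ2} prove the following for an Einstein manifold $M$ with such an obstruction. If $\Delta_L\geq2E$ on transverse traceless tensors, then $M\times\mathbb R^k$ is isolated among complete shrinkers. The spaces in Koiso's list satisfy this inequality \cite{Ko1}.

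\begin{corollary}
Let $M$ be an irreducible symmetric space of compact type with $\Delta_L\ge2E$ on transverse traceless tensors, for instance a space \eqref{list} or a complex Grassmannian. Then $M\times\mathbb R^k$ is isolated among all complete shrinking Ricci solitons in the pointed Gromov--Hausdorff topology.
\end{corollary}

Our last statement was known for the Grassmannians with $p\neq q$, including the projective spaces (see \cite{HMW}). In the other cases the cubic criterion used there gives no information.

\begin{corollary}
Every irreducible Hermitian symmetric space of compact type, other than $S^2$, is dynamically unstable for the Ricci flow.
\end{corollary}

\begin{proof}
By \cite{HMW} we may exclude the Grassmannians with $p\ne q$. In the remaining cases there is $v\in\cC$ with $W_4(v)>0$. This follows from Propositions \ref{herm} and \ref{grass}, and from \eqref{sp} with $\xi=0$.

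Choose a curve $(G_t,f_t)$ tangent to $v$ with $\cE=O(t^3)$, as in Lemma \ref{stat}. Near $g$, the minimiser defining Perelman's entropy $\nu$ is non-degenerate and depends analytically on the metric \cite[Lemma 2.2]{SW}. So the minimiser for $G_t$ differs by $O(t^3)$ from the scale $1/(2E)$ and the normalised function $f_t$. Therefore
\[
\nu(G_t)=\nu(g)+\frac{W_4(v)}{2E}t^4+O(t^5).
\]
Thus $g$ is not a local maximum of $\nu$, and such a soliton is dynamically unstable \cite{Kr2}.
\end{proof}

\end{document}
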